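\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\KW}{\mathsf K}
\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\mathsf b}
\newcommand{\wc}{\mathsf c}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\Link}{\mathsf{Link}}
\newcommand{\Br}{\mathfrak b}

\title{On bi-infinite paths in the antiferromagnetic loop $O(1)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the loop $O(1)$ model on the hexagonal lattice with edge weight $x\in(1,\infty]$. At $x=\infty$, where the loops form the complement of a dimer configuration, Glazman and Rey proved that there are either infinitely many loops around every face or a unique bi-infinite path. We show that the first alternative holds for every finite $x>1$. The Gibbs measure is then unique and satisfies Russo--Seymour--Welsh estimates. The proof derives a weak form of positive association from a Poincar\'e inequality.

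At $x=\infty$ we do not exclude the bi-infinite path, but we sharpen the dichotomy. The law of the number of loops around a face depends on the slope through a single real parameter, and this number diverges as the slope approaches the frozen boundary.
\end{abstract}

\maketitle

\section{Introduction}

In the loop $O(n)$ model one samples disjoint cycles, called \emph{loops}, on the hexagonal lattice. Each loop has weight $n$ and each edge has weight $x$. For $n\in[0,2]$, loops are predicted to occur at all scales once $x$ reaches a critical value $x_c(n)$ \cite{Nie82}. We refer to \cite{PS19} for a survey and to \cite{GHZ25} for recent progress.

This paper concerns $n=1$, where $x_c=1/\sqrt3$ and the loops are the domain walls of the Ising model on the triangular lattice. For $x\le1$ the Ising model is ferromagnetic, and Russo--Seymour--Welsh (RSW) estimates for $1/\sqrt3<x\le1$ follow from the FKG inequality and \cite{Tas16}.

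For $x>1$ the FKG inequality fails. Beffara and Gayet \cite{BG17} proved RSW estimates for sufficiently weak antiferromagnetic couplings; they work on the Union Jack lattice and indicate that the argument adapts to the triangular one. For $1<x<\sqrt3$, Crawford, Glazman, Harel and Peled \cite{CGHP25} showed that either every face is surrounded by infinitely many loops or there is a bi-infinite path. At $x=\infty$, Glazman and Rey \cite{GR24} proved this dichotomy, with a \emph{unique} bi-infinite path, for each non-frozen ergodic Gibbs measure. They report that nothing is known for $\sqrt3<x<\infty$.

The bi-infinite path is the main obstacle. Translation invariance and finite energy rule it out in a half-plane \cite{KK26}, but not in the plane \cite{HM09}.

Let $\mathbb H$ be the hexagonal lattice with faces centered at the points $i+je^{\pi i/3}$, $i,j\in\Z$. Let $\Lambda_r$ be the rhombus given by $|i|,|j|\le r$. A \emph{loop configuration} is a set $\omega$ of edges of $\mathbb H$ in which all degrees are $0$ or $2$.

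\begin{Def}
Let $x\in(0,\infty)$. A law on loop configurations is a \emph{Gibbs measure} for the loop $O(1)$ model if, for each finite edge set $E$ and given $\omega\setminus E$, the compatible configurations have probabilities proportional to $x^{|\omega\cap E|}$.
\end{Def}

Our main result removes the second alternative at every finite edge weight.

\begin{Thm}\label{thm:main}
For every $x\in(1,\infty)$, the loop $O(1)$ model has a unique Gibbs measure. Almost surely, it has no bi-infinite path and infinitely many loops around every face. Moreover, there are $c,r_0>0$ such that, for all $r\ge r_0$ and conditionally on any configuration outside $\Lambda_{3r}$,
\[
c\le\P(\text{some loop in }\Lambda_{2r}\setminus\Lambda_r\text{ surrounds }0)\le1-c.
\]
\end{Thm}

We now turn to $x=\infty$. Here all degrees are $2$, so $\omega$ is the complement of a dimer configuration. The non-frozen ergodic Gibbs measures are indexed by the angles $\theta_1,\theta_2,\theta_3>0$ of a triangle, and the three types of dimers have probabilities $\theta_i/\pi$ \cite{She05,KOS06}. Set
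\[
\Br:=\cot\theta_1+\cot\theta_2+\cot\theta_3\in[\sqrt3,\infty).
\]
This is the cotangent of the Brocard angle of the triangle. It tends to infinity exactly when the slope approaches the frozen boundary.

\begin{Thm}\label{thm:packed}
Let $x=\infty$, and let $N\in\{0,1,\dots,\infty\}$ be the number of loops around a given face. The law of $N$ depends only on $\Br$, and $N\to\infty$ in probability as $\Br\to\infty$. In particular, $\Br$ alone decides which alternative of \cite{GR24} holds, and the density of edges on bi-infinite paths tends to $0$ as $\Br\to\infty$.
\end{Thm}

One would like to have Theorem~\ref{thm:main} on the whole range $x\in(1,\infty]$. We fall short at the endpoint: our constants degenerate as $x\to\infty$, and we cannot decide the dichotomy at $x=\infty$ for any value of $\Br$.

\medskip\noindent\textbf{Our approach and tools.}
The proof of Theorem~\ref{thm:main} has three parts.

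First, we prove strong mixing at every positive temperature. The star-triangle transformation gives an Ising model with imaginary couplings, whose Kac--Ward matrix is a contraction by a norm bound of Lis \cite{Lis14}. This controls free boundary conditions. For arbitrary boundary conditions, the main step is the arc reversal Lemma~\ref{lem:reverse}: reversing the spins on a boundary arc has sub-exponential cost. Combined with the Pfaffian formula of \cite{GBK78}, it yields a Poincar\'e inequality. As in \cite{MOS94}, it matters that the boundary is one-dimensional.

Second, we show that the Poincar\'e inequality implies a weak FKG inequality. We write the measure as a Gaussian mixture of product measures, as in \cite{BB19}, and prove that conditional probabilities of events are rarely small. The comparison of quenched and annealed probabilities is inspired by \cite{AGMT16}; a quenched FKG inequality is also central in \cite{GHZ25}.

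Third, the weak FKG inequality suffices to run Tassion's RSW argument \cite{Tas16}.

Theorem~\ref{thm:packed} uses the integrable structure of the fully packed model \cite{Res91,WN93} and track exchanges in the spirit of Grimmett and Manolescu \cite{GM14}.

\section{Notation and the spin representation}

Except in Section~\ref{sec:packed}, we fix $x\in(1,\infty)$. The constants $c,C>0$ depend only on $x$ and may change from line to line.

\subsection{Spins}
We identify the face at $i+je^{\pi i/3}$ with the \emph{site} $(i,j)\in\Z^2$. Each loop configuration is the set of domain walls of exactly two spin configurations $\sigma\in\{\pm1\}^{\Z^2}$. Choosing one of them uniformly turns a Gibbs measure for loops into an Ising Gibbs measure at coupling $\beta=-\frac12\log x$. A function $f$ of the spins is \emph{even} if $f(-\sigma)=f(\sigma)$.

A \emph{triangle} is a set $t(v)=\{v,v+(1,0),v+(0,1)\}$. Two adjacent sites lie in exactly one triangle, and a triangle has $0$ or $2$ disagreeing pairs. Hence $x^{|\omega|}$ is proportional to $\prod_tW_t$, where
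\[
W_t:=1+m\sum_{\{u,v\}\subset t}\sigma_u\sigma_v,\qquad m:=\frac{1-x^2}{1+3x^2}\in\left(-\tfrac13,0\right).
\]

\subsection{Rectangles}
A \emph{rectangle} is a set of triangles $R=\{t(i,j):i_0\le i<i_1,\ j_0\le j<j_1\}$. Its boundary $\partial R$ is the cyclically ordered set of its sites on the four sides of $[i_0,i_1]\times[j_0,j_1]$. Its other sites are \emph{interior}. We also regard $\Lambda_n$ as a rectangle.

The \emph{free} measure $\mu_R$ is proportional to $\prod_{t\in R}W_t$, and $\mu_R^\tau$ is $\mu_R$ conditioned on $\sigma=\tau$ on $\partial R$. For $\tau\in\{-1,0,1\}^{\partial R}$, set
\[
Z_R(\tau):=\mu_R\Big[\prod_{y\in\partial R}(1+\tau_y\sigma_y)\Big].
\]
This is an even function of $\tau$. When $\tau$ has no zeros, it is proportional to the partition function with boundary condition $\tau$. A zero entry averages over the two signs.

Changing $k$ spins, or $k$ entries of $\tau$, changes weights and $Z_R$ by a factor of at most $C^k$. We call this \emph{finite energy}.

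\section{Input from the planar Ising model}

\subsection{The Kac--Ward expansion}
Joining each triangle to its three sites gives a second hexagonal lattice $\G$. Let $\G_R$ be the part of it that comes from $R$. Fix $\kappa>1$ with $q:=\kappa\sqrt{3|m|}<1$. For $\eps\colon E(\G_R)\to[-\kappa,\kappa]$, define
\[
W_t^\eps:=1+m\sum_{\{u,v\}\subset t}\eps_{tu}\eps_{tv}\sigma_u\sigma_v>0,\qquad F^\eps:=\prod_{t\in R}W_t^\eps/W_t.
\]
We say that $\eps$ is \emph{supported on} a rectangle $A$ if $\eps=1$ off $\G_A$. If $\eps$ takes values in $\{-1,0,1\}$, a \emph{defect} is an edge with $\eps=0$, or a bounded face of $\G_R$ around which the product of $\eps$ is $-1$.

For $\eps\in\{0,1\}^3$, the functions $W_t^\eps/W_t$ span the even functions on $t$. An even monomial in the spins of $A$ is a product of even monomials on its triangles. Therefore:
\begin{equation}\label{eq:span}
\parbox{0.82\textwidth}{each even monomial on $A$ is a linear combination of functions $F^\eps$ supported on $A$, with coefficients of total mass at most $C^{|A|}$.}
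\end{equation}

\begin{Lem}\label{lem:KW}
\begin{enumerate}
\item As $R$ exhausts the plane, $\mu_R$ converges to a translation-invariant Gibbs measure $\mu$. If $A\subset R$ is at distance $d$ from $\partial R$, the marginals of $\mu_R$ and $\mu$ on $A$ differ by at most $C^{|A|}e^{-cd}$ in total variation.
\item Let $\eps$ be supported on $A$. Let $F_1,\dots,F_n$ be translates of $F^\eps$ whose supports lie in $R$, at distance at least $d$ from each other and from $\partial R$. Then
\[
\big|\log\mu_R(F_1\cdots F_n)-n\log\mu(F^\eps)\big|\le Cn|A|e^{-cd}.
\]
\item If $\eps\in\{-1,0,1\}^{E(\G_R)}$ has $n$ defects, then $\mu_R(F^\eps)\le C^n$.
\item For $y,z\in\partial R$, the correlation $G_{yz}:=\mu_R(\sigma_y\sigma_z)$ satisfies $|G_{yz}|\le Ce^{-c\|y-z\|_1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal Z(\eps)$ be the average of $\prod_{t\in R}W_t^\eps$ over uniform spins, so that $\mu_R(F^\eps)=\mathcal Z(\eps)/\mathcal Z(1)$. Expanding the product shows that $\mathcal Z(\eps)$ is the generating function of even subgraphs of $\G_R$ with edge weights $\sqrt m\,\eps_e$.

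The Kac--Ward formula (see \cite{KLM13}) states that $\mathcal Z(\eps)^2=\det(I-\KW_\eps)$. The matrix $\KW_\eps$ is indexed by oriented edges. Its entry at $(e,f)$ is the weight of $f$ times $e^{i\theta/2}$ if $f$ continues $e$ without backtracking and turns by $\theta$; it is zero otherwise.

Up to a permutation and the diagonal matrix of weights, $\KW_\eps$ has one block for each vertex. Each block is a submatrix of the circulant with first row $(0,e^{i\pi/6},e^{-i\pi/6})$, whose norm is $\sqrt3$. Thus $\|\KW_\eps\|\le q$, and
\[
\log\mathcal Z(\eps)=-\sum_{k\ge1}\frac1{2k}\sum_e(\KW_\eps^k)_{ee}.
\]
The entry $(\KW_\eps^k)_{ee}$ has modulus at most $q^k$ and is a sum over closed walks of length $k$ from $e$.

Consider the setting of (2). For $k\le cd$, no such walk meets two supports, or a support and $\partial R$. So the $k$-th term of $\log\mathcal Z$ changes by $n$ times a number that does not depend on $R$. For larger $k$, at most $Cn|A|k^2$ diagonal entries change. This proves that $\mu_R(F^\eps)$ converges, and it proves (2). Item (1) follows by \eqref{eq:span}, since odd functions have mean zero.

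For (3), suppose that there is no defect within distance $Ck$ of $e$. Then the product of $\eps$ along each closed walk of length $k$ from $e$ is $1$. So at most $Cnk^2$ entries of order $k$ change.

For (4), join $y$ and $z$ by an edge of weight $s$ in the outer face. This multiplies $\mathcal Z(1)$ by $1+sG_{yz}$. Differentiating the Kac--Ward formula at $s=0$ writes $G_{yz}$ as a bounded combination of entries of $(I-\KW_1)^{-1}=\sum_k\KW_1^k$ between edges at $y$ and edges at $z$.
\end{proof}

\subsection{The Pfaffian expansion}
Let $I,J$ be disjoint arcs of $\partial R$. Let $\mathcal M$ be the set of non-empty partial matchings in which each pair has one point in $I$ and one in $J$.

For $M\in\mathcal M$, define $\tau^M$ as follows. For each pair of $M$, reverse the sign of $\tau$ on one of the two arcs between its points. Then set the matched entries to zero. Since $Z_R$ is even, $Z_R(\tau^M)$ does not depend on the choice of arcs.

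\begin{Lem}\label{lem:pf}
Let $\tau=\tau_I+\tau_J$, with $\tau_I$ and $\tau_J$ supported on $I$ and $J$. If $Y$ is either $Z_R(\tau_I)Z_R(\tau_J)$ or $Z_R(\tau_I-\tau_J)$, then
\[
|Y-Z_R(\tau)|\le\sum_{M\in\mathcal M}Z_R(\tau^M)\prod_{yz\in M}2|G_{yz}|.
\]
\end{Lem}

\begin{proof}
In a planar Ising model with free boundary, the correlation of spins on the outer face is the Pfaffian of their two-point functions, taken in cyclic order \cite{GBK78}. This identity is rational in the edge weights, so it holds on $\G_R$ with weights $\sqrt m$. Thus
\[
Z_R(\tau)=\sum_M(-1)^{\mathrm{cr}(M)}\prod_{yz\in M}\tau_y\tau_zG_{yz},
\]
where $M$ runs over all partial matchings of $\partial R$ and $\mathrm{cr}$ counts crossings.

Replace $G_{yz}$ by $G_{yz}+sG_{yz}$ for all pairs joining $I$ to $J$. The sum becomes $Z_R(\tau_I)Z_R(\tau_J)$ when $s=-1$, and $Z_R(\tau_I-\tau_J)$ when $s=-2$.

Now expand in $s$, and let $M$ be the set of pairs that carry a factor $s$. Another pair crosses $yz\in M$ if and only if exactly one of its points lies on a given arc between $y$ and $z$. Hence the sum over the other pairs is $\pm Z_R(\tau^M)$.
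\end{proof}

\section{Structure of the proofs and easy implications}

We state four lemmata, each of which feeds into the next, and deduce Theorem~\ref{thm:main}.

\begin{Lem}[Arc reversal]\label{lem:reverse}
For every $\eta>0$ there are $h$ and $C_\eta$ with the following property. Let $R$ have both sides at least $h$, let $\tau\in\{-1,0,1\}^{\partial R}$ and let $y,z\in\partial R$. Then reversing $\tau$ on an arc between $y$ and $z$ changes $\log Z_R(\tau)$ by at most $\eta\|y-z\|_1+C_\eta$.
\end{Lem}

Write $\sigma^v$ for $\sigma$ with the spin at $v$ reversed.

\begin{Lem}[Mixing]\label{lem:mix}
\begin{enumerate}
\item Let $\lambda\in(0,1)$. As $n\to\infty$, we have $\mu^\tau_{\Lambda_n}(E)/\mu^{\tau'}_{\Lambda_n}(E)\to1$, uniformly in $\tau,\tau'$ and in non-empty events $E$ determined in $\Lambda_{\lambda n}$.
\item For all $R$, $\tau$ and $f$, with the sum running over interior sites,
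\[
\Var_{\mu_R^\tau}(f)\le C\sum_v\mu_R^\tau\big[(f(\sigma^v)-f(\sigma))^2\big].
\]
\end{enumerate}
\end{Lem}

By item (1), $\mu$ is the only Ising Gibbs measure. It is therefore invariant under all lattice symmetries and under $\sigma\mapsto-\sigma$.

\begin{Lem}[Weak FKG inequality]\label{lem:fkg}
For all $p>0$ and $k\ge1$ there is $c(p,k)>0$ such that any increasing local events $E_1,\dots,E_k$ with $\mu(E_i)\ge p$ satisfy $\mu(E_1\cap\dots\cap E_k)\ge c(p,k)$.
\end{Lem}

A \emph{plus curve} is a curve contained in the union of the closed faces with spin $+1$.

\begin{Lem}[Crossings]\label{lem:rsw}
Let $\gamma$ be a polygonal curve and let $\delta>0$. For large $r$, the $\mu$-probability that some plus curve is within Fr\'echet distance $\delta r$ of $r\gamma$ is bounded away from zero. If $\gamma$ is closed, the plus curve can be taken closed.
\end{Lem}

Lemma~\ref{lem:reverse} is proved in Section~\ref{sec:reverse}, Lemmata~\ref{lem:mix} and~\ref{lem:fkg} in Section~\ref{sec:end}, and Lemma~\ref{lem:rsw} in Appendix~\ref{app:rsw}.

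\begin{proof}[Proof of Theorem~\ref{thm:main} assuming the lemmata]
Uniqueness for loops follows from uniqueness for spins. By Lemma~\ref{lem:rsw}, each of the following events has probability bounded away from zero:
\begin{itemize}
\item a plus circuit around $0$ in $\Lambda_{1.4r}\setminus\Lambda_{1.1r}$;
\item a minus circuit around $0$ in $\Lambda_{1.9r}\setminus\Lambda_{1.6r}$;
\item a plus curve in $\Lambda_{2.2r}$ from $\Lambda_{0.9r}$ to the outside of $\Lambda_{2.1r}$.
\end{itemize}
By Lemma~\ref{lem:mix}(1), the same holds for the intersection of the first two events. That intersection forces a loop around $0$ in $\Lambda_{2r}\setminus\Lambda_r$, while the third event forbids one. By Lemma~\ref{lem:mix}(1) again, both bounds survive conditioning outside $\Lambda_{3r}$.

Apply the lower bound at the scales $r=4^k$, from the outside inwards. This gives infinitely many loops around $0$, and so around every face. A bi-infinite path would have to cross one of them.
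\end{proof}

\section{Arc reversal lemma}\label{sec:reverse}

We show that under any boundary condition most boxes look like $\mu$, and that a box sampled from $\mu$ is cheap to twist. The reversal is then carried out along a row of such boxes.

\begin{Lem}\label{lem:TI}
Every translation-invariant Gibbs measure $\nu$ agrees with $\mu$ on even local functions.
\end{Lem}

\begin{proof}
Fix $\eps$ supported on a rectangle $A$ and write $F=F^\eps$. Let $\cF_R$ be generated by the spins that are not interior to $R$, and let $\mathcal T$ be the tail $\sigma$-field. Set
\[
f:=\log\frac{\nu(F\mid\mathcal T)}{\mu(F)},\qquad f_d:=\log\frac{\nu(F\mid\cF_{\Lambda_d})}{\mu(F)}.
\]
Tile a square $R$ by $n^2$ translates $v+\Lambda_d$, and denote translated functions by a superscript $v$. The set $V:=\{v:f^v>0\}$ is tail-measurable, hence $\cF_R$-measurable.

The tiles are independent given their boundaries. By finite energy, $\nu(\cdot\mid\cF_R)\le C^{dn}\mu_R$ on $R$. So Jensen's inequality and Lemma~\ref{lem:KW}(2) give, for large $d$,
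\[
\nu\Big(\sum_{v\in V}f_d^v\,\Big|\,\cF_R\Big)\le\log\nu\Big(\prod_{v\in V}\frac{F^v}{\mu(F)}\,\Big|\,\cF_R\Big)\le Cdn+Cn^2|A|e^{-cd}.
\]
Take expectations, divide by $n^2$ and let $n\to\infty$. We obtain $\nu(f_d\mathbf 1_{f>0})\le C|A|e^{-cd}$. As $d\to\infty$, the bounded functions $f_d$ converge to $f$. Thus $f\le0$ almost surely, and $\nu(F)\le\mu(F)$.

The function $\eps\mapsto\mu(F^\eps)-\nu(F^\eps)$ is therefore non-negative on $[-\kappa,\kappa]^{E(\G_A)}$. It is affine in each variable and vanishes at the interior point $\eps\equiv1$. So it vanishes identically, and \eqref{eq:span} concludes the proof.
\end{proof}

Let $B$ be a rectangle of width $w^2$ and height $w$. For $\tau\in\{\pm1\}^{\partial B}$, let $\tau'$ be $\tau$ reversed on the bottom side. Define the even local function $\rho_B:=Z_B(\tau')/Z_B(\tau)$ of $\tau=\sigma|_{\partial B}$.

\begin{Lem}\label{lem:typical}
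For large $w$, we have $\mu(-\log\rho_B)\le Cw$.
\end{Lem}

\begin{proof}
\emph{Step 1: the top and bottom sides decouple.} Let $R$ be a square of side $3w^4$ with $B$ at its center. Let $D\subset R$ be the band of full width and height $w$ that contains $B$. Let $I$ and $J$ be the top and bottom sides of $D$.

Under $\mu_R$, the law of the spins $(\tau_I,\tau_J)$ is proportional to $U(\tau_I)Z_D(\tau_I+\tau_J)U'(\tau_J)$, where $U$ and $U'$ are even. By Lemma~\ref{lem:pf}, its total variation distance to the law of $(\tau_I,-\tau_J)$ is at most
\[
\sum_{M\in\mathcal M}\mu_R\Big[\frac{Z_D(\tau^M)}{Z_D(\tau)}\Big]\prod_{yz\in M}2|G_{yz}|,
\]
where $G$ refers to $D$.

The expectation has the form $\mu_R(F^\eps)$. Indeed, reversing $\tau_y$ amounts to setting $\eps_{ty}=-1$ for the triangles $t\in D$ at $y$. Setting $\tau_y=0$ splits the site $y$ in two. As $y$ has degree at most $3$ in $\G_R$, this amounts to deleting at most one edge. All defects of $\eps$ are next to matched points, so the expectation is at most $C^{|M|}$ by Lemma~\ref{lem:KW}(3).

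By Lemma~\ref{lem:KW}(4), the sum is at most $\exp(Cw^4e^{-cw})-1$. By Lemma~\ref{lem:KW}(1), the marginals of $\mu_R$ and $\mu$ on $B$ differ by at most $C^{w^3}e^{-cw^4}$. Let $\bar p$ be the law under $\mu$ of the spins on the top and bottom sides of $B$. We conclude that reversing the bottom side changes $\bar p$ by at most $e^{-cw}$ in total variation.

\emph{Step 2: the entropy bound.} Let $p$ be the law of $\sigma|_{\partial B}$ under $\mu$. By finite energy,
\[
\frac{p(\tau)}{p(\tau')}\le C^w\,\frac{\bar p(\tau)}{\bar p(\tau')}.
\]
The last ratio is always at most $C^{w^2}$. By Step 1, it exceeds $2$ with probability at most $2e^{-cw}$. Hence $\mu[\log(p(\tau)/p(\tau'))]\le Cw$.

Define $\rho'$ by $p(\tau')/p(\tau)=\rho_B\rho'$. The substitution $\tau\leftrightarrow\tau'$ gives $\mu(\rho')=\mu(\rho_B)$. The latter equals $\mu(F^\eps)$ for an $\eps$ whose only defects are at the two ends of the bottom side, so it is at most $C$. By Jensen's inequality,
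\[
\mu(-\log\rho_B)=\mu\big[\log(p(\tau)/p(\tau'))\big]+\mu(\log\rho')\le Cw+\log C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reverse}]
Zero entries are averages, so we may assume that $\tau$ has none.

\emph{Step 1: strips.} Choose $w$ with $\mu(-\log\rho_B)\le\eta w^2/2$. We claim that there is $h\ge w^2$ such that, for every rectangle $S$ with both sides at least $h$ and every $\tau$, the average of $\mu_S^\tau(-\log\rho_{B+v})$ over the translates $B+v\subset S$ is at most $\eta w^2$. Otherwise, a subsequential limit of averaged translates of such measures would be a translation-invariant Gibbs measure contradicting Lemma~\ref{lem:TI}.

Let $S$ have height $h$ and width $r\ge h$. Group the translates of $B$ by their height and their horizontal position modulo $w^2$. Each class is a row of adjacent boxes that covers all but at most $2w^2$ columns. Some class $B_1,\dots,B_n$ satisfies $\sum_i\mu_S^\tau(-\log\rho_{B_i})\le\eta r$.

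Let $\tau'$ be $\tau$ reversed on the bottom side of $S$. In $Z_S(\tau')$, change variables by reversing all spins on or below the bottom line of the boxes $B_i$. Using finite energy on the vertical sides and the uncovered columns, and then Jensen's inequality,
\[
\frac{Z_S(\tau')}{Z_S(\tau)}\ge C^{-h}\mu_S^\tau\Big(\prod_i\rho_{B_i}\Big)\ge C^{-h}e^{-\eta r}.
\]
Exchanging $\tau$ and $\tau'$ gives $|\log(Z_S(\tau')/Z_S(\tau))|\le\eta r+Ch$. For $r<h$ this holds by finite energy. Since $Z_S$ is even, the same bound holds for the top side. The symmetry $(i,j)\mapsto(j,i)$ gives it for vertical strips.

\emph{Step 2: general arcs.} Suppose that $y$ and $z$ lie on the same side of $R$. Let $S\subset R$ be the strip of thickness $h$ that has the segment $[y,z]$ as a side. Fix the spins that are not interior to $S$ and apply Step 1. Only a bounded number of triangles outside $S$ are affected.

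Suppose next that $y$ and $z$ face each other on opposite sides, say at the same height. Take a strip $S\subset R$ of full width and height $h$ that contains both. Reverse all spins on or below its bottom side, apply Step 1, and correct at most $2h+2$ boundary spins.

Any reversal is, up to a global sign and a bounded number of spins, a composition of at most two of these operations, of total length $\|y-z\|_1$.
\end{proof}

\section{End of the proof: deducing Lemmata~\ref{lem:mix} and~\ref{lem:fkg}}\label{sec:end}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
\emph{Step 1: factorization up to a constant.} Let $L$ be large, and let $R$ have height at most $L$ and width at least $L^{1/3}$. We claim that $Z_R(\tau)$ is within a constant factor of a function of the left half of $\tau$ times a function of the right half.

Apply Lemma~\ref{lem:reverse} with $\eta$ equal to half the decay rate in Lemma~\ref{lem:KW}(4). If the height is less than $h$, the claim holds by finite energy. Otherwise, let $I$ and $J$ be the parts of $\partial R$ at horizontal distance at least $g$ to the left and to the right of the middle. Then
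\[
\sum_{y\in I,\,z\in J}2|G_{yz}|\,e^{\eta\|y-z\|_1+C_\eta}\le Ce^{-cg}+CLe^{-cL^{1/3}}.
\]
The first term accounts for pairs of points on the horizontal sides, and the second for all other pairs. Fix $g$ so that the right side is at most $1/4$ for large $L$. By Lemmata~\ref{lem:pf} and~\ref{lem:reverse},
\[
\left|\frac{Z_R(\tau_I)Z_R(\tau_J)}{Z_R(\tau_I+\tau_J)}-1\right|\le e^{1/4}-1<\frac12 .
\]
Restoring the $O(g)$ remaining entries of $\tau$ costs a constant factor. This proves the claim.

\emph{Step 2: bands.} Consider a band of height at most $L$ and width at least $L^{2/3}$, with fixed spins on its top and bottom sides. Its partition function is a kernel $\mathcal K(\xi,\xi')$ in the spins on its left and right sides.

This kernel is a product of at least $cL^{1/3}$ kernels to which Step 1 applies. Each of them has bounded projective diameter, so it contracts Hilbert's metric by a fixed factor \cite{Bir57}. Thus there are positive functions $\varphi,\psi$ with
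\begin{equation}\label{eq:band}
\mathcal K(\xi,\xi')=(1+O(\delta_L))\,\varphi(\xi)\psi(\xi'),\qquad\delta_L:=e^{-cL^{1/3}}.
\end{equation}
The same holds with the two directions exchanged.

\emph{Step 3: item (1).} Each site of $\partial\Lambda_n$ is separated from $\Lambda_{\lambda n}$ by such a band, with $L=2n$. By \eqref{eq:band}, changing its spin multiplies $\mu^\tau_{\Lambda_n}(E)$ by $1+O(\delta_{2n})$. There are $O(n)$ such sites.

\emph{Step 4: item (2).} We use the standard bisection argument; see \cite{BCC02}. Let $\Gamma(L)<\infty$ be the best constant in
\[
\Var_{\mu_R^\tau}(f)\le\Gamma(L)\sum_v\mu_R^\tau(\Var_vf)
\]
over all $\tau$ and all $R$ with sides at most $L$. Here $\Var_v$ is the variance given all spins except $\sigma_v$.

Suppose that such an $R$ has width greater than $2L/3$. Its middle third contains $s\ge cL^{1/3}$ disjoint vertical bands of width $\lceil L^{2/3}\rceil$. Each band is the overlap of two rectangles $R_1,R_2$ of width at most $2L/3$ that cover $R$.

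Let $P_i$ be the conditional expectation given the spins not interior to $R_i$. By \eqref{eq:band}, $\|P_1P_2\|\le C\delta_L$ on functions of mean zero, and so $\|P_1+P_2\|\le1+C\delta_L$ there. Hence
\[
\Var(f)\le(1+C\delta_L)\big(\|f-P_1f\|^2+\|f-P_2f\|^2\big).
\]
Apply the inequality in $R_1$ and in $R_2$, and average over the $s$ bands. Each site is counted twice for at most one band, so we lose a factor $1+1/s$. Treating the height in the same way gives
\[
\Gamma(L)\le(1+CL^{-1/3})^2\,\Gamma(2L/3)
\]
for large $L$. Thus $\Gamma$ is bounded.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fkg}]
It suffices to treat $\pi=\mu_R^\tau$ with constants independent of $R$ and $\tau$. Write
\[
\pi(\sigma)\propto\exp\big(\tfrac12\sigma\cdot Q\sigma+b\cdot\sigma\big),
\]
where $Q_{uv}=\beta$ for neighbors, $Q_{vv}=1+6|\beta|$, and all other entries vanish. The matrix $Q$ is positive definite and $\|Q\|\le C$.

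Given $\sigma$, let $\phi$ be Gaussian with mean $Q\sigma$ and covariance $Q$. Given $\phi$, the law of $\sigma$ is then proportional to $e^{(b+\phi)\cdot\sigma}$, which is a product measure. For a non-trivial event $E$, set
\[
g(\phi):=\P(E\mid\phi),\qquad\Psi:=\sqrt{2\log(1/g)}.
\]

\emph{Step 1: $\Psi$ is $1$-Lipschitz.} This is the level-one inequality (cf.\ \cite{Tal96}). For a unit vector $a$, put $X:=a\cdot(\sigma-\E[\sigma\mid\phi])$. Then $a\cdot\nabla\log g=\E[X\mid E,\phi]$. By the inequalities of Jensen and Hoeffding, for all $\lambda>0$,
\[
\lambda\,\E[X\mid E,\phi]\le\log\E[e^{\lambda X}\mid E,\phi]\le\log(1/g)+\lambda^2/2.
\]
Taking $\lambda=\Psi$ gives $|\nabla\log g|\le\Psi$, that is, $|\nabla\Psi|\le1$.

\emph{Step 2: $\Var(\Psi)\le C$.} The Gaussian Poincar\'e inequality gives $\Var(\Psi\mid\sigma)\le\|Q\|$. It remains to bound the variance of $H(\sigma):=\E[\Psi\mid\sigma]$.

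Let $L_v$ be the density of the law of $\phi$ given $\sigma^v$ with respect to its law given $\sigma$. Then
\[
H(\sigma^v)-H(\sigma)=\Cov(\Psi,L_v\mid\sigma),\qquad\Cov(L_u,L_v\mid\sigma)=e^{4\sigma_u\sigma_vQ_{uv}}-1.
\]
The last matrix has bounded entries, and at most seven of them are non-zero in each row. So its norm is at most $C$. By Bessel's inequality,
\[
\sum_v\big(H(\sigma^v)-H(\sigma)\big)^2\le C\Var(\Psi\mid\sigma)\le C.
\]
Lemma~\ref{lem:mix}(2) now gives $\Var(H)\le C$.

\emph{Step 3: conclusion.} If $\pi(E)\ge p$, then $g\ge p/2$ with probability at least $p/2$. By Chebyshev's inequality, $\E\Psi\le\sqrt{2\log(2/p)}+\sqrt{2C/p}$. A second application gives $\delta=\delta(p,k)>0$ with $\P(g<\delta)\le1/(2k)$.

Hence, with probability at least $1/2$, all of $E_1,\dots,E_k$ have conditional probability at least $\delta$ given $\phi$. The Harris inequality \cite{Har60} for the product measure yields $\pi(E_1\cap\dots\cap E_k)\ge\delta^k/2$.
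\end{proof}

\section{The fully packed case}\label{sec:packed}

We now prove Theorem~\ref{thm:packed}. We embed the model in a family with a parameter $u$. Changing $u$ preserves the way strands connect across a horizontal line, and likewise across a vertical one. Alternating the two operations changes the slope.

\subsection{The seven-tile model and input from the dimer model}
For $u\in(0,\pi/3]$, set $\wa=\sin(\pi/3-u)$, $\wb=\sin u$ and $\wc=\sin(\pi/3)$. Each edge of $\Z^2$ is \emph{occupied} or \emph{vacant}. At each vertex, the occupied edges among $N,E,S,W$ are joined by one of seven tiles:
\[
\begin{array}{c|ccccccc}
\text{tile}&\emptyset&WN&SE&WE&SN&WN,SE&WS,NE\\\hline
\text{weight}&\wa&\wc&\wc&\wb&\wb&\wa&\wb
\end{array}
\]
This is the $A_2^{(1)}$ loop model with loop weight $1$.

At $u=\pi/3$, five tiles of equal weight remain. Split each vertex into an edge, with $W,S$ attached to one end and $N,E$ to the other. This gives the fully packed model on $\mathbb H$, with the same faces and the same loops \cite{Res91,DEI16}.

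The tiles satisfy the Yang--Baxter equation \cite{WN93,DEI16}. We use its standard consequence on a cylinder. Give each vacant horizontal edge an extra weight $r>0$. Then two consecutive rows with parameters $u$ and $u'$ \emph{commute}: for any prescribed vacancies above and below them, and any prescribed pairing of the occupied edges there, the total weight does not depend on the order of the rows. The crossing that exchanges the rows is invertible because $|u-u'|<\pi/3$. It is compatible with the weight $r$ because it conserves the number of vacancies.

The vacant edges alone form a six-vertex model with $\wa(\wa+\wb)+\wb^2=\wc^2$. It is therefore a periodic bipartite dimer model \cite{FS06}, with characteristic polynomial $\wa+\wb-\wb\zeta-\wb\xi-\wa\zeta\xi$. For $\operatorname{Im}\zeta>0$, let $s_u(\zeta)$ be the conjugate of the root $\xi$:
\[
s_u(\zeta):=\frac{\wa+\wb-\wb\bar\zeta}{\wb+\wa\bar\zeta}.
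\]
By \cite{She05,KOS06}, there is a unique ergodic Gibbs measure $\P_{u,\zeta}$ in which vacancies have density $\arg\zeta/\pi$ on vertical edges and $\arg s_u(\zeta)/\pi$ on horizontal edges. It is the unique translation-invariant maximizer of the free energy when vacant horizontal and vertical edges get extra weights $|\zeta|$ and $|s_u(\zeta)|$. Its free energy is the growth rate of the partition function of the $L\times L$ torus with this slope. The measure $\P_{\pi/3,\zeta}$ is the dimer measure of the triangle with vertices $0,1,\zeta$.

\subsection{Exchanging rows}
\emph{Level} $j$ is the set of vertical edges between rows $j-1$ and $j$.

\begin{Lem}\label{lem:half}
Under $\P_{u,\zeta}$, almost surely every strand leaving level $0$, upwards or downwards, returns to level $0$.
\end{Lem}

\begin{proof}
By invariance under the rotation by $\pi$, it suffices to consider downward strands. Call an occupied edge \emph{deep} if its downward strand never returns to its level. Suppose that deep edges exist. By translation invariance, they have a positive density, which is the same at all levels. For $u=\pi/3$ this gives infinitely many bi-infinite paths, contradicting \cite{GR24}.

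Let $u<\pi/3$. Map each deep edge at level $1$ to the last visit of its strand to level $0$. This is a translation-covariant injection into the deep edges at level $0$. The densities are equal, so it is almost surely onto. In particular, no two deep edges at level $0$ are joined without passing through level $1$.

Take two consecutive deep edges at level $0$. The occupied edges between them are paired among themselves from below. Suppose that in row $0$ all horizontal edges between and next to them are occupied. Then we can choose the last two tiles alternately at the occupied columns, so as to pair consecutive edges from above. This joins the two deep edges below level $1$. By the Gibbs property, we reach a contradiction once we show that this situation can be produced by a finite modification above level $0$.

Let $H$ be the height function of the vacancies, with $H(\cdot,j)$ defined on the faces at level $j$. Its only constraints are that $H(i+1,j)-H(i,j)$ and $H(i,j)-H(i,j+1)$ lie in $\{0,1\}$. We need $H(i,1)=H(i,0)$ for $i$ in a finite interval. Replace $H$ by its maximum with the admissible functions
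\[
(i',j')\mapsto H(i,0)-(i-i')_+-(j'-1)_+
\]
for these $i$. Nothing changes for $j'\le0$. Both vacancy densities lie in $(0,1)$, so by the ergodic theorem only finitely many values change.
\end{proof}

Thus the two half-planes define perfect matchings $\pi^+$ and $\pi^-$ of the occupied edges at level $0$.

\begin{Lem}\label{lem:exchange}
The joint law of $(\pi^+,\pi^-)$ under $\P_{u,\zeta}$ does not depend on $u$.
\end{Lem}

\begin{proof}
Consider a cylinder of circumference $L$, with $\lfloor L\arg\zeta/\pi\rfloor$ vacancies per level and $r=|\zeta|$. The transfer matrices $T_u$ of the vacancies commute, and they are primitive for $u<\pi/3$. So they have common positive left and right eigenvectors. With these vectors as boundary weights, every finite sequence of rows carries a probability measure, and these measures are consistent under the removal of end rows.

When all rows have parameter $u$, the measure converges locally to $\P_{u,\zeta}$ as $L\to\infty$. Indeed, the top eigenvalue of $T_u$ is at least $(2^{-L}\operatorname{tr}T_u^L)^{1/L}$, and the trace is a torus partition function. By upper semicontinuity of entropy, any limit has at least the free energy of $\P_{u,\zeta}$. It is translation-invariant and has the same density of vertical vacancies. So it is the maximizer.

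Now take $4k$ rows centered at level $0$. In the first arrangement, the $2k$ central rows have parameter $u$ and the others have parameter $u'$. In the second, the roles are exchanged. Rows commute on each side of level $0$, so the partial matchings induced on level $0$ have the same law in both arrangements.

Fix a finite window of level $0$ and $\delta>0$. By Lemma~\ref{lem:half}, for large $k$ and then large $L$, the following holds in each arrangement with probability at least $1-\delta$: all strands from the window return within distance $k$. On this event they use only central rows. So the laws of their endpoints under $\P_{u,\zeta}$ and $\P_{u',\zeta}$ differ by at most $4\delta$ in total variation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packed}]
The number $N$ of loops around a face at level $0$ is a function of $(\pi^+,\pi^-)$. By Lemma~\ref{lem:exchange}, its law $\mathcal N(\zeta)$ does not depend on $u$.

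The reflection in the diagonal preserves the tile weights and exchanges the two vacancy densities. So it maps $\P_{u,\zeta}$ to $\P_{u,s_u(\zeta)}$, and $\mathcal N\circ s_u=\mathcal N$ for all $u$.

Each $s_u$ is an orientation-reversing isometry of the hyperbolic upper half-plane, and it fixes $\zeta_*=e^{i\pi/3}$. It depends continuously and non-trivially on $u$. The maps $s_u\circ s_{u'}$ are therefore rotations about $\zeta_*$ whose angles fill an interval, and they generate all such rotations. Hence $\mathcal N(\zeta)$ depends only on the hyperbolic distance $d(\zeta,\zeta_*)$. For the triangle $0,1,\zeta$,
\[
\Br=\frac{1+|\zeta|^2+|1-\zeta|^2}{2\operatorname{Im}\zeta}=\sqrt3\,\cosh d(\zeta,\zeta_*).
\]
This proves the first claim.

For the second, take $u=\pi/6$ and $\zeta=1+i\delta$, so that $\Br=\delta+1/\delta$. As $\delta\to0$, we have $s_u(\zeta)\to1/2$, so both vacancy densities tend to $0$. Since $\wa=\wb$, the tiles converge locally to independent uniform choices between the last two tiles. These are the loops of critical bond percolation on $\Z^2$, for which $N=\infty$ almost surely \cite{Har60}. The event $\{N\ge k\}$ is open, so its probability tends to $1$.

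Finally, a bi-infinite path forces $N<\infty$ for every face, and $N=0$ for the faces that border it.
\end{proof}

\appendix
\section{Crossing estimates: Tassion's argument}\label{app:rsw}

We prove Lemma~\ref{lem:rsw} by adapting \cite{Tas16} to hexagons. Every use of Lemma~\ref{lem:fkg} below involves a bounded number of increasing events whose probabilities are bounded below. All curves are plus curves unless stated otherwise, and $B(s)$ is the closed Euclidean disc of radius $s$.

\medskip\noindent\textbf{Cores.}
For an integer $s$, let $\cH_s$ be the regular hexagon centered at $0$ with two sides on the lines $\operatorname{Re}z=\pm s$. Number its sides cyclically.

Either a plus curve in $\cH_s$ joins side $1$ to one of the sides $3,4,5$, or a minus curve joins side $2$ to side $6$. By symmetry, $\mu(1\leftrightarrow4)+3\mu(1\leftrightarrow3)\ge1$. The events $1\leftrightarrow3$ and $2\leftrightarrow4$ together imply $1\leftrightarrow4$. So Lemma~\ref{lem:fkg} gives $\mu(1\leftrightarrow4)\ge8c_0$ for some $c_0>0$ and all $s$.

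With probability bounded below, all three pairs of opposite sides are joined. All such crossings then lie in one component, which we call the \emph{core}.

\medskip\noindent\textbf{Links.}
For $v\in\{s,2s\}$, let $\Link(s,v)$ be the event that $\cH_s$ and $v+\cH_s$ have cores, and that these are joined within $B(5s)$.

Suppose that $\mu(\Link(s,v))\ge p$. Consider an $n$-step path in the triangular lattice of mesh $v$, and intersect the corresponding translated and rotated links. With probability at least $c(p,n)$, some curve follows the path within distance $10s$, and it is closed if the path is. In particular, let $\cC_s$ be the event that a closed curve in $B(200s)\setminus B(s)$ winds around $0$. Then
\begin{equation}\label{eq:chain}
\mu(\Link(s,v))\ge p\quad\Longrightarrow\quad\mu(\cC_s)\ge c(p).
\end{equation}
It thus suffices to prove $\mu(\Link(s,s))\ge c$ along an unbounded sequence of scales with bounded ratios.

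For an interval $J$, let $X_s(J)$ be the event that a curve in $\cH_s$ joins the left side to a point $s+iy$ with $y\in J$. By reflection, $\mu(X_s[0,\infty))\ge4c_0$. Let $\alpha_s\le s$ be the largest integer $\alpha\ge0$ with $\mu(X_s[\alpha,\infty))\ge c_0$. Then
\begin{equation}\label{eq:alpha}
\mu(X_s[\alpha_s+1,\infty))<c_0,\qquad\mu(X_s[0,\alpha_s+1])\ge3c_0.
\end{equation}

\medskip\noindent\emph{Step 1. There is $c_1>0$ such that, if $\alpha_t\ge2$ and $\alpha_{2t}\le4\alpha_t$, then $\mu(\Link(2t,2t))\ge c_1$.}

By \eqref{eq:alpha}, some interval $J$ of length $\alpha_t/2$ has $\mu(X_{2t}(J))\ge3c_0/10$. Choose $y\in\sqrt3\,\Z$ with $J\subset(y-\alpha_t,y+\alpha_t)$, so that $t+iy$ is a site. Require the following events:
\begin{itemize}
\item $X_{2t}(J)$ and its mirror image in the line $\operatorname{Re}z=t$;
\item the four reflections of $X_t[\alpha_t,\infty)$, translated to the hexagon $t+iy+\cH_t$;
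\item cores in $\cH_{2t}$, $2t+\cH_{2t}$ and $t+iy+\cH_t$.
\end{itemize}
The core of the small hexagon contains an arc that joins the points of its right side above $y+\alpha_t$ to those below $y-\alpha_t$. The curve realizing $X_{2t}(J)$ must meet this arc. The same holds for the mirror image, so the two large cores are joined. Lemma~\ref{lem:fkg} gives the bound.

\medskip\noindent\emph{Step 2. There is $s_0\ge2$ such that, if $s\ge s_0$ and $\mu(\cC_s)\ge p>0$, then $\alpha_t\ge s$ for some $t\in[2s,C(p)s]$.}

Put $t_i=10^{4i}s$, and suppose that $\alpha_{t_i}<s$ for $1\le i\le n$. For $t=t_i$, \eqref{eq:alpha} gives $\mu(X_t[0,s])\ge3c_0$. Require $X_t[0,s]$, its mirror image in the line $\operatorname{Re}z=t$, the two cores, and the translate of $\cC_s$ by $t$. Together these imply $\Link(t,2t)$. By Lemma~\ref{lem:fkg} and \eqref{eq:chain}, $\mu(\cC_{t_i})\ge p'$ for some $p'=p'(p)>0$.

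By Lemma~\ref{lem:mix}(1), for large $s_0$ the event $\cC_{t_i}$ has probability at least $p'/2$ given the spins outside $B(t_{i+1}/2)$. So one of $\cC_{t_1},\dots,\cC_{t_{n-1}}$ occurs with probability at least $1-(1-p'/2)^{n-1}$.

Let $t=t_n$ and translate these events by $t$. A closed curve realizing one of them contains an arc in $\cH_t$ that joins the right side above height $s$ to the right side below height $-s$. Every curve realizing $X_t[0,s]$ meets this arc. Therefore
\[
c_0>\mu(X_t[s,\infty))\ge3c_0-(1-p'/2)^{n-1}.
\]
This bounds $n$ in terms of $p$.

\medskip\noindent\emph{Step 3. Iteration.}
Let $s\ge s_0$ and $\mu(\cC_s)\ge p$, and take $t$ from Step 2. Since $\alpha_t\ge t/C(p)$ and $\alpha_{2^kt}\le2^kt$, the sequence $\alpha_{2^kt}$ can grow by a factor greater than $4$ at most $\log_2C(p)$ times in a row. So Step 1 applies at one of these scales. It gives $s'\in[2s,C'(p)s]$ with $\mu(\Link(s',s'))\ge c_1$.

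By \eqref{eq:chain}, $\mu(\cC_{s'})\ge c(c_1)$, and this bound does not depend on $p$. Start from $s=s_0$, where $\mu(\cC_{s_0})>0$ by finite energy, and iterate. This produces the required sequence of scales.\qed

\begin{thebibliography}{AGMT16}

\bibitem[AGMT16]{AGMT16} D.~Ahlberg, S.~Griffiths, R.~Morris, and V.~Tassion, \emph{Quenched Voronoi percolation}, Adv. Math. \textbf{286} (2016).

\bibitem[BB19]{BB19} R.~Bauerschmidt and T.~Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. \textbf{276} (2019).

\bibitem[BCC02]{BCC02} L.~Bertini, N.~Cancrini, and F.~Cesi, \emph{The spectral gap for a Glauber-type dynamics in a continuous gas}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{38} (2002).

\bibitem[BG17]{BG17} V.~Beffara and D.~Gayet, \emph{Percolation without FKG}, arXiv:1710.10644, revised version.

\bibitem[Bir57]{Bir57} G.~Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. \textbf{85} (1957).

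\bibitem[CGHP25]{CGHP25} N.~Crawford, A.~Glazman, M.~Harel, and R.~Peled, \emph{Macroscopic loops in the loop $O(n)$ model via the XOR trick}, Ann. Probab. \textbf{53} (2025).

\bibitem[DEI16]{DEI16} T.~Dupic, B.~Estienne, and Y.~Ikhlef, \emph{The fully packed loop model as a non-rational $W_3$ conformal field theory}, arXiv:1606.05376.

\bibitem[FS06]{FS06} P.~L. Ferrari and H.~Spohn, \emph{Domino tilings and the six-vertex model at its free-fermion point}, J. Phys. A \textbf{39} (2006).

\bibitem[GBK78]{GBK78} J.~Groeneveld, R.~J. Boel, and P.~W. Kasteleyn, \emph{Correlation-function identities for general planar Ising systems}, Physica A \textbf{93} (1978).

\bibitem[GHZ25]{GHZ25} A.~Glazman, M.~Harel, and N.~Zelesko, \emph{Planar percolation and the loop $O(n)$ model}, arXiv:2508.20917.

\bibitem[GM14]{GM14} G.~Grimmett and I.~Manolescu, \emph{Bond percolation on isoradial graphs: criticality and universality}, Probab. Theory Related Fields \textbf{159} (2014).

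\bibitem[GR24]{GR24} A.~Glazman and L.~Rey, \emph{On loops in the complement of dimers}, arXiv:2412.11708.

\bibitem[Har60]{Har60} T.~E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960).

\bibitem[HM09]{HM09} O.~H\"aggstr\"om and P.~Mester, \emph{Some two-dimensional finite energy percolation processes}, Electron. Commun. Probab. \textbf{14} (2009).

\bibitem[KK26]{KK26} F.~R. Klausen and N.~Kravitz, \emph{Half-plane non-coexistence without FKG}, arXiv:2602.12261.

\bibitem[KLM13]{KLM13} W.~Kager, M.~Lis, and R.~Meester, \emph{The signed loop approach to the Ising model: foundations and critical point}, J. Stat. Phys. \textbf{152} (2013).

\bibitem[KOS06]{KOS06} R.~Kenyon, A.~Okounkov, and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math. \textbf{163} (2006).

\bibitem[Lis14]{Lis14} M.~Lis, \emph{Phase transition free regions in the Ising model via the Kac--Ward operator}, Comm. Math. Phys. \textbf{331} (2014).

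\bibitem[MOS94]{MOS94} F.~Martinelli, E.~Olivieri, and R.~H. Schonmann, \emph{For 2-D lattice spin systems weak mixing implies strong mixing}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem[Nie82]{Nie82} B.~Nienhuis, \emph{Exact critical point and critical exponents of $O(n)$ models in two dimensions}, Phys. Rev. Lett. \textbf{49} (1982).

\bibitem[PS19]{PS19} R.~Peled and Y.~Spinka, \emph{Lectures on the spin and loop $O(n)$ models}, Springer Proc. Math. Stat. (2019).

\bibitem[Res91]{Res91} N.~Yu. Reshetikhin, \emph{A new exactly solvable case of an $O(n)$-model on a hexagonal lattice}, J. Phys. A \textbf{24} (1991).

\bibitem[She05]{She05} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem[Tal96]{Tal96} M.~Talagrand, \emph{How much are increasing sets positively correlated?}, Combinatorica \textbf{16} (1996).

\bibitem[Tas16]{Tas16} V.~Tassion, \emph{Crossing probabilities for Voronoi percolation}, Ann. Probab. \textbf{44} (2016).

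\bibitem[WN93]{WN93} S.~O. Warnaar and B.~Nienhuis, \emph{Solvable lattice models labelled by Dynkin diagrams}, J. Phys. A \textbf{26} (1993).

\end{thebibliography}
\end{document}
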